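\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ov}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\Qbar}{\ov{\Q}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
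\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Rational points on covers of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjectures of Bombieri and Lang predict that the moduli space of curves of genus $g$ with a sufficiently high level structure has finitely many rational points over every number field. We prove, for every $g\geq 2$, that there is a level structure for which this holds, even after compactifying the moduli space. We deduce an analogue in genus $g$ of the theorem of Darmon and Granville. We also show that a curve over a number field is determined by the outer Galois action on a single finite quotient of its geometric fundamental group.

The proof uses covers of surfaces of the kind found by Malestein--Putman and Klukowski to attach to every curve a Prym variety which does not degenerate with the curve. A computation of the determinant of its Hodge bundle then reduces the problem to Faltings's finiteness theorem for abelian varieties.
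\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod_g$ and Teichm\"uller space $\mc{T}_g$. Let $\mc{M}_g\subset\ov{\mc{M}}_g$ be the moduli stacks of smooth and of stable curves of genus $g$, and let $M_g\subset\ov{M}_g$ be their coarse spaces.

For a subgroup $\Gamma\subset\Mod_g$ of finite index, the quotient $M^\Gamma=\mc{T}_g/\Gamma$ is the moduli space of curves with $\Gamma$-level structure. We write $\ov{M}^\Gamma$ for the normalisation of $\ov{M}_g$ in the function field of $M^\Gamma$. Both are varieties over $\Qbar$, the second is projective, and if $\Gamma$ is torsion-free then $M^\Gamma\to\mc{M}_g$ is a finite \'etale cover.

A variety over $\Qbar$ is called \emph{Mordellic} if it has a model over a number field $K_0$ with finitely many $K$-points for every finite extension $K$ of $K_0$. This does not depend on the model.

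By the Shafarevich conjecture, proved by Faltings \cite{Fa}, $M^\Gamma$ has finitely many \emph{integral} points. Its \emph{rational} points are much less well understood. A curve with a level structure may have bad reduction at any prime, since the level structure imposes only a divisibility condition on the way in which the curve degenerates. In this article we show that a suitable divisibility condition is already enough to force finiteness.

\subsection{Lang's conjecture and level structures}

The Bombieri--Lang conjecture \cite{La} says that the rational points of a positive dimensional variety of general type are not Zariski dense. For large $m$, every subvariety of the moduli space $A_g(m)$ of principally polarised abelian varieties with level $m$ structure is of general type \cite{Br}; see \cite{Na,AVA} for earlier results in this direction. The conjecture therefore implies that $A_g(m)$ is Mordellic and, by the Torelli theorem, that $M^\Gamma$ is Mordellic for all sufficiently small $\Gamma$. Predictions of this kind, and their consequences, have been studied by Ullmo--Yafaev \cite{UY} and Abramovich--V\'arilly-Alvarado \cite{AVA}.

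For modular curves the prediction follows from the Mordell conjecture. So does the existence of a Mordellic cover of $\mc{M}_2$, because cross ratios of Weierstrass points give a quasi-finite map from a finite \'etale cover of $\mc{M}_2$ to a product of Fermat curves. Dimitrov and Ramakrishnan \cite{DR} treated Picard modular surfaces using the Albanese map and Faltings's theorem on subvarieties of abelian varieties \cite{Fa2}. For a compact Shimura variety carrying a family of abelian varieties, rational points are integral and one can apply \cite{Fa} directly; see \cite{Ul}. In greater generality there are upper bounds for the number of points of bounded height \cite{ELV,BM,Me}, but these do not give finiteness.

For $g\geq3$ it is expected that finite index subgroups of $\Mod_g$ have finite abelianisation (see \cite{Iv2}), in which case the Albanese variety of every $\ov{M}^\Gamma$ is trivial. As far as we know, the literature contains no proof for any $g\geq3$ that some $M^\Gamma$ is Mordellic, or even that its rational points are not Zariski dense over any number field.

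\subsection{Results}

\subsubsection{Mordellic covers}

Our main result is:

\begin{theorem}\label{t:main}
For every $g\geq2$ there is a torsion-free subgroup $\Gamma\subset\Mod_g$ of finite index such that the projective variety $\ov{M}^\Gamma$ is Mordellic. In particular, $\mc{M}_g$ has a finite \'etale cover with finitely many rational points over every number field.
\end{theorem}

This is proved in Section \ref{s:main}. The conclusion in fact holds for all covers which are suitably ramified along the boundary. Recall that a \emph{multitwist} is a product of powers of Dehn twists about disjoint simple closed curves.

\begin{theorem}\label{t:level}
For every $g\geq2$ there is an integer $N_0(g)$ with the following property. Let $n=9N^2$ for an integer $N\geq N_0(g)$. Let $\Gamma\subset\Mod_g$ be a subgroup of finite index which acts trivially on $H_1(\Sigma,\Z/m)$ for some $m\geq3$, and suppose that every multitwist in $\Gamma$ is the $n$-th power of a multitwist. Then $\ov{M}^\Gamma$ is Mordellic.
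\end{theorem}

The theorem applies to the Prym level structures of Looijenga \cite{Lo} and to the nilpotent level structures of class at least $3$ of Pikaart--de Jong \cite{PdJ}, once the level is sufficiently divisible. The multitwists in the corresponding groups are computed in these references.

\subsubsection{A Darmon--Granville theorem in genus $g$}

Let $C$ be a curve over a number field $K$ with stable reduction at a finite place $v$. Let $R$ be the completed strict henselisation of the local ring at $v$. At a node of the special fibre, the stable model over $R$ has a local equation $xy=a$. The valuation of $a$, normalised so that $v(K^\times)=\Z$, is the \emph{thickness} of the node.

For a semistable elliptic curve the thickness is the valuation of the minimal discriminant. The method of Darmon and Granville \cite{DG}, in signature $(2,3,n)$, shows that for $n\geq7$ there are only finitely many semistable elliptic curves over $K$ whose minimal discriminant ideal is an $n$-th power. In higher genus we prove:

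\begin{theorem}\label{t:DG}
Let $g\geq2$ and let $n=9N^2$ with $N\geq N_0(g)$. Let $K$ be a number field and $S$ a finite set of places of $K$. Up to $K$-isomorphism, there are only finitely many curves of genus $g$ over $K$ which have stable reduction at every finite place outside $S$, with all nodes of thickness divisible by $n$.
\end{theorem}

The Shafarevich conjecture for curves is the special case in which there are no nodes outside $S$.

\subsubsection{Finite quotients of the fundamental group}

Let $\ell$ be a prime. For a curve $C$ over $K$, let $\Delta_C$ be the maximal pro-$\ell$ quotient of its geometric fundamental group. Let $\Delta_C^{(j)}$ be the quotient of $\Delta_C$ by the $j$-th term of its Frattini series. This is a finite $\ell$-group with an outer action of $G_K=\Gal(\ov{K}/K)$, and $\Delta_C^{(1)}$ is the $\ell$-torsion of the Jacobian. Mochizuki \cite{Mo} proved that the outer action on $\Delta_C$ determines $C$. We show that a finite quotient suffices.

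\begin{theorem}\label{t:anab}
Let $g\geq2$ and let $\ell$ be an odd prime.
\begin{enumerate}
\item There is an integer $j_0=j_0(g,\ell)$ such that, for every number field $K$ and finite set of places $S$, there are only finitely many curves $C$ of genus $g$ over $K$ for which $G_K\to\Out(\Delta_C^{(j_0)})$ is unramified outside $S$.
\item For every curve $C$ of genus $g$ over a number field $K$ there is an integer $j$ with the following property. If $C'$ is a curve of genus $g$ over $K$ and there is an isomorphism $\Delta_C^{(j)}\cong\Delta_{C'}^{(j)}$ compatible with the outer actions of $G_K$, then $C'\cong C$ over $K$.
\end{enumerate}
\end{theorem}

No assumption is made in (2) on the primes of bad reduction of $C'$.

\begin{remark}
Our results do not cover abelian level structures, since the corresponding subgroups contain all Dehn twists about separating curves. Like Faltings's theorem, they give no bound for the heights of the points.
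\end{remark}

\subsection{Methods}

We construct an abelian scheme over the whole of a projective variety $\ov{M}^\Gamma$, with finite classifying map. Once this is done, finiteness follows from \cite{Fa} just as it does for compact Shimura varieties. There are two inputs.

The first is topological. Beauville \cite{Be} observed that the Prym variety of a double cover does not degenerate if the cover becomes ramified at every node. We therefore look for a cover $\Sigma_1\to\Sigma$ and a cyclic cover $\Sigma_2\to\Sigma_1$ which is nontrivial on every lift of every essential simple closed curve in $\Sigma$. The existence of such covers is closely related to the question of whether lifts of simple closed curves span the homology of a cover. After work of Farb--Hensel \cite{FH} and Koberda--Santharoubane \cite{KS}, that question was answered negatively, with rational coefficients, by Malestein--Putman \cite{MP} for punctured surfaces and by Klukowski \cite{Kl} for closed ones. The group theoretic statement that we need, Lemma \ref{l:power}, is essentially theirs; we include a short proof. That such covers give representations in which powers of transvections or of Dehn twists act trivially is also known; see \cite{MP,BPS}.

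The second input is a formula for the determinant of the Hodge bundle of the Prym variety. We need neither a Torelli theorem nor any knowledge of the global monodromy. The determinant is additive, so Mumford's relation expresses it in terms of the degrees of the lifts of simple closed curves. We arrange for all these degrees to be equal. The result is then a multiple of $\kappa-\epsilon\delta$ for a small $\epsilon>0$, and this class is ample by the theorem of Cornalba and Harris \cite{CH}.

\subsection{Organisation of the article}

The covers of $\Sigma$ are constructed in Section \ref{s:covers}. In Section \ref{s:prym} we show that the associated Prym period map extends over the boundary and is finite. Section \ref{s:proofs} contains the proofs of the four theorems stated above.

\subsection{Notation}

A \emph{curve} over a field is smooth, projective and geometrically connected, unless it is called stable. A \emph{simple loop} is an essential simple closed curve in a surface, and $T_\gamma$ is the Dehn twist about a simple loop $\gamma$. Covers of surfaces are finite, connected and unbranched. A \emph{lift} of $\gamma$ to a cover is a connected component of its preimage.

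We write $\Pi=\pi_1(\Sigma)$. For a family of stable curves, $\lambda$ is the determinant of the Hodge bundle, $\kappa$ is the pushforward of $c_1(\omega)^2$, and $\delta$ is the class of the boundary of the stack $\ov{\mc{M}}_g$.

\subsection{Statement on AI use}

This article was written by an AI system. The proofs do not depend on any computer calculation.

\section{Covers in which no simple loop splits}\label{s:covers}

In this section we construct the tower of covers on which the rest of the article is based.

Fix an odd prime $p$. Let $\Sigma_0\to\Sigma$ be the Galois cover whose group is the largest quotient of $\Pi$ of exponent $p$ and nilpotency class $2$, and let $h$ be the genus of $\Sigma_0$. Fix also a prime $\ell$, possibly equal to $p$, and a power $q$ of $\ell$ such that
\begin{equation}\label{e:q}
q=\ell\geq 2h\qquad\text{or}\qquad q=\ell^k\ \text{ with }k\geq2h.
\end{equation}
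Put
\begin{equation}\label{e:en}
e=pq,\qquad n_0=p\ell e=p^2\ell q .
\end{equation}

\begin{proposition}\label{p:tower}
There are covers $\Sigma_2\to\Sigma_1\to\Sigma$, with $\Sigma_2\to\Sigma_1$ cyclic of degree $\ell$, such that:
\begin{enumerate}
\item For every simple loop $\gamma\subset\Sigma$, each lift of $\gamma$ to $\Sigma_1$ has degree $e$ over $\gamma$, and each lift to $\Sigma_2$ has degree $\ell e$.
\item The subgroup $\pi_1(\Sigma_2)\subset\Pi$ contains the $\ell e$-th power of every element of $\Pi$.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{s:tower}, after two lemmas.

\subsection{The first cover}

\begin{lemma}\label{l:first}
Every lift to $\Sigma_0$ of a simple loop $\gamma\subset\Sigma$ has degree $p$ and is nonseparating.
\end{lemma}

\begin{proof}
The Galois group has exponent $p$, so for the first assertion it suffices to show that $\gamma$ has nontrivial image in it. A nonseparating loop is nonzero in $H_1(\Sigma,\F_p)$. A separating loop is $\prod_{i\leq j}[a_i,b_i]$, with $1\leq j<g$, for suitable standard generators of $\Pi$. Let $x,y$ generate the Heisenberg group of order $p^3$, which has exponent $p$ because $p$ is odd. Send $(a_1,b_1)$ to $(x,y)$, $(a_g,b_g)$ to $(y,x)$, and the other generators to $1$. This defines a homomorphism on $\Pi$ which takes $\gamma$ to $[x,y]\neq1$.

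A lift of a nonseparating loop to any cover is nonseparating, since its image in the rational homology of the base is nonzero. So it remains to treat a separating $\gamma$, and we may replace $\Sigma_0$ by the intermediate cover with group $H_1(\Sigma,\F_p)$. This group is $H'\oplus H''$, where the two summands come from the two sides of $\gamma$. The dual graph of the preimage of $\gamma$ has a vertex for each coset of $H'$ or of $H''$, and an edge for each element of $H'\oplus H''$. It is a complete bipartite graph with at least two vertices in each part, so none of its edges separates.
\end{proof}

\subsection{Characters which do not vanish on $q$-th powers}

Let $\Lambda=\pi_1(\Sigma_0)$, with standard generators $a_1,b_1,\dots,a_h,b_h$, and let $H=H_1(\Sigma_0,\F_\ell)$. For $\gamma\in\Lambda$ let $\bar\gamma$ be its class in $H$.

For odd $\ell$ the next lemma follows from \cite[Definition 10 and Proposition 13]{Kl}, and its analogue for free groups is in \cite{MP}. The idea of realising a polynomial without nontrivial zeros as a $q$-th power map comes from these papers.

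\begin{lemma}\label{l:power}
There is a normal subgroup $\Lambda_1\subset\Lambda$ of finite index containing all $q$-th powers, and a homomorphism $\xi:\Lambda_1\to\F_\ell$, with the following property: if $\bar\gamma\neq0$, then $\gamma$ has order exactly $q$ in $\Lambda/\Lambda_1$ and $\xi(\gamma^q)\neq0$.
\end{lemma}

\begin{definition}
A function $f:H\to\ov{\F}_\ell$ is \emph{realisable} if there is a normal subgroup $\Lambda'\subset\Lambda$ of finite index containing all $q$-th powers, and a homomorphism $\xi:\Lambda'\to\ov{\F}_\ell$, such that $\xi(\gamma^q)=f(\bar\gamma)$ for all $\gamma\in\Lambda$.
\end{definition}

By intersecting subgroups, we see that realisable functions form an $\ov{\F}_\ell$-vector space. Let $V=\Hom(H,\ov{\F}_\ell)$, with the symplectic form
\[
\langle u,v\rangle=\sum_{i=1}^h\bigl(u(a_i)v(b_i)-u(b_i)v(a_i)\bigr).
\]

\begin{lemma}\label{l:real}
Let $u,v\in V$.
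\begin{enumerate}
\item The function $v$ is realisable.
\item If $\langle u,v\rangle=0$, then the function $u^{q-1}v$ is realisable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\Lambda'$ be the kernel of $\Lambda\to H_1(\Sigma_0,\Z/q)$. The integral homology class of an element of $\Lambda'$ is uniquely divisible by $q$. We obtain $\xi$ by dividing it by $q$, reducing modulo $\ell$ and applying $v$.

For (2), let $F$ be a finite field containing the values of $u$ and $v$, and let $R=F[t]/(t^q)$. Let $G$ be the finite group of maps $z\mapsto\alpha z+c$ with $\alpha\in1+tR$ and $c\in R$. The commutator of $z\mapsto\alpha z+c$ and $z\mapsto\alpha'z+c'$ is the translation by $(\alpha-1)c'-(\alpha'-1)c$. Send each standard generator $s$ of $\Lambda$ to the map
\[
z\mapsto(1+u(s)t)z+v(s).
\]
The product $\prod_i[a_i,b_i]$ goes to the translation by $\langle u,v\rangle t=0$, so we get a homomorphism $\rho:\Lambda\to G$.

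If $\rho(\gamma)$ is $z\mapsto\alpha z+c$, then $\alpha\equiv1+u(\bar\gamma)t$ modulo $t^2$ and $c\equiv v(\bar\gamma)$ modulo $t$. Since $q$ is a power of the characteristic, $\alpha^q=1$ and $\rho(\gamma^q)$ is the translation by
\[
(1+\alpha+\dots+\alpha^{q-1})c=(\alpha-1)^{q-1}c=u(\bar\gamma)^{q-1}v(\bar\gamma)\,t^{q-1}.
\]
The translations by elements of $Ft^{q-1}$ form a central subgroup of $G$. We take $\Lambda'$ to be its preimage and $\xi$ to be the coefficient of $t^{q-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:power}]
It is enough to find a realisable function $f$ with values in $\F_\ell$ which vanishes only at $0$. Indeed, we then compose the corresponding $\xi$ with an $\F_\ell$-linear retraction $\ov{\F}_\ell\to\F_\ell$, and let $\Lambda_1$ be the intersection of $\Lambda'$ with the kernel of $\Lambda\to H_1(\Sigma_0,\Z/q)$. We consider the two cases of \eqref{e:q} separately.

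\smallskip

Suppose first that $q=\ell^k$ with $k\geq2h$. Let $x\in H$ be nonzero. Since $\dim H\leq k$, there is an $\F_\ell$-linear map $u:H\to\F_q$ with kernel $\F_\ell x$. The linear forms $v\mapsto\langle u,v\rangle$ and $v\mapsto v(x)$ on $V$ are not proportional. Otherwise $u$ would be a multiple of the intersection pairing with $x$, whose kernel has dimension $2h-1>1$. Hence there is a $v\in V$ with $\langle u,v\rangle=0$ and $v(x)=1$.

The function $u^{q-1}$ is $0$ on $\F_\ell x$ and $1$ elsewhere. By Lemma \ref{l:real} the function $f_x=v-u^{q-1}v$ is realisable. It takes the value $c$ at $cx$ for $c\in\F_\ell$, and it vanishes outside $\F_\ell x$. We let $f$ be the sum of the $f_x$ over a set of generators of the lines in $H$.

\smallskip

Now suppose that $q=\ell\geq2h$, so that $\ell$ is odd. We claim that the elements $u^{\ell-1}v$ with $\langle u,v\rangle=0$ span $\Sym^\ell V$. Let $\phi$ be a linear form on $\Sym^\ell V$ which vanishes on all of them. Define polynomial $1$-forms $\eta$ and $\theta$ on the affine space $V$ by
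\[
\eta_u(v)=\phi(u^{\ell-1}v),\qquad\theta_u(v)=\langle u,v\rangle.
\]
The derivative of $\eta_u(v)$ in the direction $v'$ is $(\ell-1)\phi(u^{\ell-2}vv')$. This is symmetric in $v$ and $v'$, so $\eta$ is closed. By hypothesis $\eta$ vanishes on the kernel of $\theta$, so $\eta=r\theta$ for a rational function $r$. Therefore
\[
0=\theta\wedge d\eta=r\,\theta\wedge d\theta.
\]
The form $d\theta$ is twice the symplectic form and $\dim V\geq4$, so $\theta\wedge d\theta\neq0$. Thus $r=0$, and $\phi(u^{\ell-1}v)=0$ for all $u,v\in V$. The powers $u^{\ell-1}$ span $\Sym^{\ell-1}V$ because $(\ell-1)!$ is invertible. Hence $\phi=0$, which proves the claim.

By Lemma \ref{l:real}, every homogeneous polynomial of degree $\ell$ on $H$ is therefore realisable. Since $\dim H\leq\ell$, we can embed $H$ linearly in the extension of $\F_\ell$ of degree $\ell$. We let $f$ be the restriction of the norm.
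\end{proof}

\subsection{Proof of Proposition \ref{p:tower}}\label{s:tower}

Let $\Sigma_1\to\Sigma_0$ be the cover corresponding to $\Lambda_1$, and let $\Sigma_2\to\Sigma_1$ be the cover corresponding to the kernel of $\xi$. The latter is cyclic of degree $\ell$ because $\xi\neq0$.

By Lemma \ref{l:first}, a lift $\gamma_0$ of $\gamma$ to $\Sigma_0$ has degree $p$ and is a nonseparating simple loop, so its class in $H$ is nonzero. By Lemma \ref{l:power}, each lift of $\gamma_0$ to $\Sigma_1$ has degree $q$ over $\gamma_0$. Such a lift is represented by the $q$-th power of a $\Lambda$-conjugate of $\gamma_0$, so $\xi$ does not vanish on it. Its preimage in $\Sigma_2$ is therefore connected, and (1) follows.

For $\gamma\in\Pi$ we have $\gamma^p\in\Lambda$, $\gamma^{pq}\in\Lambda_1$ and $\gamma^{pq\ell}\in\ker\xi$. This proves (2). \qed

\section{The Prym period map}\label{s:prym}

We keep the tower of Proposition \ref{p:tower} and let $\sigma$ generate the Galois group of $\Sigma_2\to\Sigma_1$. In this section we let the complex structure on $\Sigma$ vary and study the resulting family of Prym varieties. The main result is Theorem \ref{t:finite}.

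\subsection{The local structure of $\ov{M}^\Gamma$}\label{s:local}

We recall some standard facts; see \cite[Chapters XV and XVI]{ACG}. Let $B$ be the base of a Kuranishi family of a complex stable curve $D$, and let $B^*\subset B$ be the locus of smooth fibres. Let $\widetilde{B}$ be a component of the preimage of $B^*/\Aut(D)$ in $\mc{T}_g$. Its stabiliser $I\subset\Mod_g$ is an extension of $\Aut(D)$ by the free abelian group generated by the Dehn twists about the vanishing cycles. We call the subgroups $I$ obtained in this way \emph{local groups}.

The analytic space $\ov{M}^\Gamma$ is covered by connected normal open sets $U$ with
\[
U\cap M^\Gamma=\widetilde{B}/(\Gamma\cap I),
\]
where $U$ is the normalisation of $B/\Aut(D)$ in this cover. In particular:

\begin{lemma}\label{l:etale}
Let $\Gamma'\subset\Gamma$ be subgroups of finite index in $\Mod_g$ such that $\Gamma'\cap I=\Gamma\cap I$ for every local group $I$. Then $\ov{M}^{\Gamma'}\to\ov{M}^\Gamma$ is finite and \'etale.
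\end{lemma}

\subsection{A moduli space of towers}\label{s:X}

Consider the stack over $\Qbar$ which classifies the following data:
\begin{itemize}
\item a curve $C$ of genus $g$ and a connected \'etale cover $C_2\to C$ of the same degree as $\Sigma_2\to\Sigma$,
\item an automorphism $\sigma$ of $C_2$ over $C$ of order $\ell$, and
\item a basis of the $p$-torsion of the Jacobian $J_2$ of $C_2$.
\end{itemize}
Since $p\geq3$, an automorphism of $C_2$ which acts trivially on $J_2[p]$ is the identity. So these data have no automorphisms, and the stack is a scheme which is finite \'etale over $\mc{M}_g$. Choose a basis of $H_1(\Sigma_2,\F_p)$, and let $X$ be the connected component determined by our tower and this basis.

Then $X=M^{\Gamma_X}$, where $\Gamma_X$ is the group of mapping classes which have a lift to $\Sigma_2$ commuting with $\sigma$ and acting trivially on $H_1(\Sigma_2,\F_p)$. This lift is unique, and it gives the monodromy of the family $C_2$ over $X$. We put $\ov{X}=\ov{M}^{\Gamma_X}$.

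Let $C_1=C_2/\langle\sigma\rangle$, with Jacobian $J_1$. The \emph{Prym variety}
\[
P=(1-\sigma)J_2\subset J_2
\]
is an abelian scheme over $X$, and $J_1\times P\to J_2$ is an isogeny. We give $P$ the polarisation induced from $J_2$. The group scheme $P[p]\subset J_2[p]$ is constant, and we choose a basis for it.

Let $\mc{A}$ be the moduli space of polarised abelian varieties of the same dimension and degree as $P$, together with a basis of the $p$-torsion. As $p\geq3$, this is a quasi-projective fine moduli scheme \cite[Chapter 7]{MFK}. We obtain a morphism $\wp:X\to\mc{A}$ over $\Qbar$.

\begin{theorem}\label{t:finite}
The morphism $\wp$ extends to a finite morphism $\ov{\wp}:\ov{X}\to\mc{A}$.
\end{theorem}

We construct the extension in Section \ref{s:extend} and prove that it is finite in Section \ref{s:conclude}.

\subsection{Extension over the boundary}\label{s:extend}

\begin{lemma}\label{l:twist}
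For every simple loop $\gamma\subset\Sigma$, the mapping class $T_\gamma^{n_0}$ lies in $\Gamma_X$ and acts trivially on $H_1(P,\Z)$.
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_s$ be the lifts of $\gamma$ to $\Sigma_2$. They all have degree $\ell e$ and $n_0=p\ell e$, so $T_\gamma^{n_0}$ lifts to $\prod_iT_{c_i}^p$. This commutes with $\sigma$, and it acts on $H_1(\Sigma_2,\Z)$ by
\[
y\mapsto y+p\sum_i\langle y,c_i\rangle c_i.
\]
The action is trivial modulo $p$, so $T_\gamma^{n_0}\in\Gamma_X$.

By Proposition \ref{p:tower}, each $c_i$ is the full preimage of a loop in $\Sigma_1$, so its homology class is fixed by $\sigma$. For any $y$ we therefore have
\[
\langle(1-\sigma)y,c_i\rangle=\langle y,(1-\sigma^{-1})c_i\rangle=0.
\]
Since $H_1(P,\Q)=(1-\sigma)H_1(\Sigma_2,\Q)$, the lemma follows.
\end{proof}

\begin{proposition}\label{p:extend}
The morphism $\wp$ extends to a morphism $\ov{\wp}:\ov{X}\to\mc{A}$ over $\Qbar$.
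\end{proposition}

\begin{proof}
Let $U\subset\ov{X}$ be an open set as in Section \ref{s:local}, with local group $I$. The $n_0$-th powers of the twists about the vanishing cycles generate a subgroup of finite index in $I$. By Lemma \ref{l:twist}, the image of $\Gamma_X\cap I$ in the automorphism group of $H_1(P,\Z)$ is therefore finite. This image is trivial modulo $p$, so it is trivial by Minkowski's lemma.

It follows that on $U\cap X$ the map $\wp$ lifts to a holomorphic map $Z$ into Siegel space. We realise Siegel space as the domain of complex symmetric matrices of operator norm less than $1$. As $U$ is normal and $Z$ is bounded, $Z$ extends holomorphically to $U$, with $\|Z\|\leq1$.

Suppose that $\|Z(u_0)\|=1$ for some $u_0\in U$. Then there are unit vectors $x,y$ such that the holomorphic function $u\mapsto y^*Z(u)x$ takes the value $1$ at $u_0$. By the maximum principle it is constant, which is impossible on $U\cap X$. So $Z$ maps all of $U$ into Siegel space.

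The local extensions of $\wp$ obtained in this way glue, because $X$ is dense in $\ov{X}$. The resulting map is algebraic since $\ov{X}$ is projective. Its graph is the closure of the graph of $\wp$, so it is defined over $\Qbar$.
\end{proof}

\subsection{The determinant of the Hodge bundle}

Let $d$ be the degree of $\Sigma_1\to\Sigma$, and let $\lambda_{\mc{A}}$ be the determinant of the Hodge bundle on $\mc{A}$. We regard $\lambda$, $\kappa$ and $\delta$ as $\Q$-Cartier classes on $\ov{M}_g$, and use the same letters for their pullbacks.

\begin{proposition}\label{p:hodge}
On $\ov{X}$ there is a numerical equivalence
\begin{equation}\label{e:hodge}
12\,\ov{\wp}^{\,*}\lambda_{\mc{A}}\equiv(\ell-1)\,d\,\Bigl(\kappa-\frac{1}{\ell e^2}\,\delta\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The stack of admissible covers is proper \cite{ACV}. So there is a smooth projective variety $Y$ with a generically finite surjective morphism $Y\to\ov{X}$, over which $C$ extends to a stable curve $\ov{C}$ and the covers $C_i\to C$ extend to admissible covers $\ov{C}_i\to\ov{C}$, for $i=1,2$. It suffices to prove \eqref{e:hodge} on $Y$.

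The cover $\ov{C}_i\to\ov{C}$ is finite, and it is \'etale away from the nodes. Over a node with equation $xy=t$, each of its points has the local form
\[
x'y'=t',\qquad x=(x')^{a},\quad y=(y')^{a},\quad t=(t')^{a},
\]
where $a$ is the degree of the corresponding lift of the vanishing cycle. In particular, the dualising sheaf of $\ov{C}_i$ is the pullback of that of $\ov{C}$, and $\ov{C}_i$ is stable. Let $\lambda_i,\kappa_i,\delta_i$ be its classes on $Y$.

Put $(d_1,e_1)=(d,e)$ and $(d_2,e_2)=(\ell d,\ell e)$. The cover $\ov{C}_i\to\ov{C}$ has degree $d_i$, so $\kappa_i=d_i\kappa$. Vanishing cycles are simple loops, so Proposition \ref{p:tower} shows that $a=e_i$ at every node of $\ov{C}_i$. Thus there are $d_i/e_i$ nodes above each node of $\ov{C}$. The divisor $\delta$ is locally the sum of the divisors of the functions $t$ attached to the nodes, and the divisor of $t'$ is $1/e_i$ times that of $t$. Hence $\delta_i=(d_i/e_i^2)\,\delta$. Mumford's relation $12\lambda_i=\kappa_i+\delta_i$ \cite[Theorem 5.10]{Mu} now gives
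\begin{equation}\label{e:diff}
12(\lambda_2-\lambda_1)=(\ell-1)d\,\kappa+\Bigl(\frac{d}{\ell e^2}-\frac{d}{e^2}\Bigr)\delta=(\ell-1)d\,\Bigl(\kappa-\frac{1}{\ell e^2}\,\delta\Bigr).
\end{equation}

It remains to identify $\lambda_2-\lambda_1$. Let $\ov{P}$ be the pullback to $Y$ of the universal abelian scheme on $\mc{A}$. Over a dense open subset of $Y$ there are homomorphisms in both directions between the semi-abelian schemes $\Pic^0(\ov{C}_1/Y)\times\ov{P}$ and $\Pic^0(\ov{C}_2/Y)$, whose composites are multiplication by a positive integer. Homomorphisms of semi-abelian schemes over a normal base extend uniquely from a dense open subset \cite[Chapter I, Proposition 2.7]{FC}. Since we are in characteristic zero, the extensions are isomorphisms on Lie algebras. So the pullback of $\lambda_{\mc{A}}$ to $Y$ is $\lambda_2-\lambda_1$, and \eqref{e:hodge} follows from \eqref{e:diff}.
\end{proof}

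\subsection{Conclusion of the proof of Theorem \ref{t:finite}}\label{s:conclude}

By \cite[Theorem 1.3]{CH}, the class $a\lambda-b\delta$ is ample on $\ov{M}_g$ if and only if $a>11b>0$. We have
\[
\kappa-\epsilon\delta=12\lambda-(1+\epsilon)\delta,
\]
so this class is ample for $0\leq\epsilon<1/11$. Since $e=pq\geq6$, this applies to $\epsilon=1/(\ell e^2)$.

The map $\ov{X}\to\ov{M}_g$ is finite, so Proposition \ref{p:hodge} shows that $\ov{\wp}^{\,*}\lambda_{\mc{A}}$ has positive degree on every complete curve in $\ov{X}$. Thus the proper morphism $\ov{\wp}$ contracts no curve, and it is finite. \qed

\section{Proofs of the finiteness theorems}\label{s:proofs}

We now deduce the results of the introduction from Theorem \ref{t:finite}. We use Faltings's theorem in the following form \cite[Satz 6]{Fa}: over a number field $K$, there are only finitely many isomorphism classes of polarised abelian varieties of given dimension and degree with good reduction outside a given finite set of places.

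\subsection{Proof of Theorem \ref{t:main}}\label{s:main}

The group $\Gamma_X$ is torsion-free, because the data classified by $X$ have no automorphisms. We show that $\ov{X}$ is Mordellic.

Choose a number field $K_0$ over which $\ov{X}$ and $\ov{\wp}$ are defined. The pullback of the universal family is a polarised abelian scheme over $\ov{X}$. For some integer $M>0$, the variety $\ov{X}$ extends to a projective scheme over $\mc{O}_{K_0}[1/M]$, and this abelian scheme extends over it.

Let $K$ be a finite extension of $K_0$. By the valuative criterion of properness, every $x\in\ov{X}(K)$ extends to an $\mc{O}_K[1/M]$-point. So the fibre of the abelian scheme at $x$ has good reduction at all places not dividing $M$. By Faltings's theorem these fibres fall into finitely many isomorphism classes, and each has finitely many bases for its $p$-torsion. Hence $\ov{\wp}(\ov{X}(K))$ is finite. Since $\ov{\wp}$ is finite, so is $\ov{X}(K)$. \qed

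\subsection{A characteristic quotient}\label{s:Q}

For the remaining theorems it is convenient to replace $\Gamma_X$ by a normal subgroup.

Let $\Pi_i=\pi_1(\Sigma_i)$ for $i=1,2$, and let $\Pi_3$ be the kernel of $\Pi_2\to H_1(\Sigma_2,\F_p)$. By Proposition \ref{p:tower}(2), $\Pi_3$ contains the $n_0$-th power of every element of $\Pi$. Its closure in the profinite completion $\widehat{\Pi}$ has finitely many images under continuous automorphisms of $\widehat{\Pi}$. Their intersection is an open characteristic subgroup which contains all $n_0$-th powers. We let $Q$ be the quotient of $\widehat{\Pi}$ by this subgroup, and put
\[
\Gamma_Q=\ker\bigl(\Mod_g\to\Out(Q)\bigr).
\]
The finite group $Q$ has exponent dividing $n_0$ and surjects onto $H_1(\Sigma,\F_p)$.

\begin{lemma}\label{l:Q}
The group $\Gamma_Q$ contains $T_\gamma^{n_0}$ for every simple loop $\gamma$, and $\ov{M}^{\Gamma_Q}$ is Mordellic.
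\end{lemma}

\begin{proof}
The twist $T_\gamma^{n_0}$ changes a based loop by inserting a conjugate of $\gamma^{\pm n_0}$ at each crossing with $\gamma$. It therefore acts trivially on $Q$.

An element of $\Gamma_Q$ has a representative which fixes the base point and induces the identity on $Q$. This representative preserves $\Pi_1\supset\Pi_2\supset\Pi_3$ and acts trivially on $\Pi_1/\Pi_2$ and $\Pi_2/\Pi_3$. Its based lift to $\Sigma_2$ thus commutes with $\sigma$ and acts trivially on $H_1(\Sigma_2,\F_p)$. Hence $\Gamma_Q\subset\Gamma_X$, and $\ov{M}^{\Gamma_Q}$ is finite over the Mordellic variety $\ov{X}$.
\end{proof}

For a curve $C$ of genus $g$ over a number field $K$, let $Q_C\cong Q$ be the corresponding characteristic quotient of its geometric fundamental group. The order of $Q$ involves only the primes $p$ and $\ell$. So, as in \cite[Section 5]{DM}, the isomorphisms $Q_C\cong Q$ up to conjugation define an \'etale $\Out(Q)$-torsor
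\[
\mc{N}\to\mc{M}_{g,\Z[1/p\ell]}.
\]
Such an isomorphism determines a level $p$ structure, so the objects of $\mc{N}$ have no automorphisms. Over $\Qbar$, the space $\mc{N}$ is a disjoint union of copies of $M^{\Gamma_Q}$.

\begin{proposition}\label{p:unram}
Let $K$ be a number field and $S$ a finite set of places. There are only finitely many $K$-isomorphism classes of curves $C$ of genus $g$ for which $G_K\to\Out(Q_C)$ is unramified outside $S$.
\end{proposition}

\begin{proof}
The field cut out by the outer action has degree at most $|\Out(Q)|$ over $K$ and is unramified outside $S$. By the Hermite--Minkowski theorem, all these fields lie in one finite Galois extension $L$ of $K$. Each curve $C_L$ then comes from a point of $\mc{N}(L)$, and this set is finite by Lemma \ref{l:Q}. So the $C_L$ lie in finitely many $L$-isomorphism classes. Finally, the curves over $K$ which become isomorphic to a given $C$ over $L$ are classified by the finite set $H^1(\Gal(L/K),\Aut(C_L))$.
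\end{proof}

\subsection{The choice of $N_0(g)$}\label{s:N0}

Take $p=3$, let $h$ be the genus of the corresponding surface $\Sigma_0$, and put
\[
N_0(g)=1+\prod_{\ell<2h}\ell^{2h},
\]
the product being over primes. Let $N\geq N_0(g)$. If $N$ has a prime factor $\ell\geq2h$, take $q=\ell$. If not, then $\ell^{2h+1}$ divides $N$ for some prime $\ell$, and we take $q=\ell^{2h}$. In both cases \eqref{e:q} holds and $n_0=9\ell q$ divides $n=9N^2$. We use these values of $p$, $\ell$ and $q$ in the next two proofs.

\subsection{Proof of Theorem \ref{t:level}}

Let $\Gamma'=\Gamma\cap\Gamma_Q$. The variety $\ov{M}^{\Gamma'}$ is finite over $\ov{M}^{\Gamma_Q}$, so it is Mordellic.

Let $I$ be a local group. Every element of $I$ has a positive power which is a multitwist. A mapping class which acts trivially on $H_1(\Sigma,\Z/m)$ with $m\geq3$ is pure \cite[Corollary 1.8]{Iv}, so every element of $\Gamma\cap I$ is itself a multitwist. By hypothesis it is then a product of $n$-th powers of Dehn twists and their inverses, and it lies in $\Gamma_Q$ by Lemma \ref{l:Q}. Thus $\Gamma\cap I=\Gamma'\cap I$.

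By Lemma \ref{l:etale}, $\ov{M}^{\Gamma'}\to\ov{M}^\Gamma$ is a finite \'etale cover of projective varieties. Let $K$ be a number field over which it is defined. By the Chevalley--Weil theorem \cite[Section 4.2]{Se}, there is a single finite extension $L$ of $K$ such that every point of $\ov{M}^\Gamma(K)$ lifts to $\ov{M}^{\Gamma'}(L)$. The latter set is finite, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{t:DG}}

Enlarge $S$ so that it contains the places dividing $p\ell$. Let $C$ be a curve as in the theorem and let $v\notin S$ be a finite place. By Proposition \ref{p:unram}, it suffices to show that $G_K\to\Out(Q_C)$ is unramified at $v$.

Let $R$ be the completed strict henselisation at $v$, and let $W$ be the ring of Witt vectors of its residue field. The stable model of $C$ over $R$ is pulled back from the universal deformation of its special fibre, by a local homomorphism
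\[
\psi:A=W[[t_1,\dots,t_{3g-3}]]\to R.
\]
We choose the parameters so that the nodes have equations $xy=t_i$ for $1\leq i\leq r$. The thickness of the $i$-th node is then the valuation of $\psi(t_i)$.

Consider the pullback of the torsor $\mc{N}$ to $\Spec A[1/t_1\cdots t_r]$. The generic point of the divisor $t_i=0$ has residue characteristic zero, and the inertia there acts through a Dehn twist. By Lemma \ref{l:Q}, the ramification index divides $n_0$. By Abhyankar's lemma and purity, the torsor extends to an \'etale torsor over the regular ring
\[
A'=A[t_1^{1/n_0},\dots,t_r^{1/n_0}].
\]
It is trivial over $A'$, since $A'$ is strictly henselian.

The valuation of each $\psi(t_i)$ is divisible by $n_0$. Every unit of $R$ is an $n_0$-th power, because $n_0$ is invertible in $R$. So $\psi$ extends to $A'$. Hence the fibre of $\mc{N}$ at $C$ is trivial over the fraction field of $R$, which means that inertia at $v$ has trivial image in $\Out(Q_C)$. \qed

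\subsection{Proof of Theorem \ref{t:anab}}

We now take $p=\ell$ and $q=\ell^{2h}$. Then $n_0$ is a power of $\ell$, so $Q_C$ is a characteristic quotient of $\Delta_C$. The terms of the Frattini series form a basis of neighbourhoods of $1$ in $\Delta_C$. So $Q_C$ is a quotient of $\Delta_C^{(j_0)}$ for some $j_0$ depending only on $g$ and $\ell$, and (1) follows from Proposition \ref{p:unram}.

For (2), let $E_j$ be the set of $K$-isomorphism classes of curves $C'$ of genus $g$ for which there is an isomorphism $\Delta_C^{(j)}\cong\Delta_{C'}^{(j)}$ compatible with the outer Galois actions. An isomorphism preserves the Frattini series, so $E_{j+1}\subset E_j$. The outer action on $\Delta_C^{(j_0)}$ is unramified outside a finite set of places, so $E_{j_0}$ is finite by (1). Hence $E_j=\bigcap_iE_i$ for large $j$.

Let $C'$ lie in this intersection. The compatible isomorphisms at the various levels form an inverse system of nonempty finite sets, so they give an isomorphism $\Delta_C\cong\Delta_{C'}$. By compactness, an automorphism of $\Delta_C$ which is inner at every finite level is inner. So this isomorphism is compatible with the outer actions of $G_K$. By Mochizuki's theorem \cite[Theorem A]{Mo}, such an isomorphism comes, up to an inner automorphism, from a $K$-isomorphism $C\cong C'$. Thus $E_j=\{C\}$ for large $j$. \qed

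\begin{remark}
For odd $\ell$, one may use \cite[Proposition 13]{Kl} and a norm form to prove Lemma \ref{l:power} for every power $q\geq2h$ of $\ell$. If $p=\ell$, then $\Sigma_0\to\Sigma$ has degree $\ell^{2g^2+g-1}$, and one can take $q=\ell^{2g^2+2g-1}$. So Theorems \ref{t:level} and \ref{t:DG} also hold with $n=\ell^{2g^2+2g+2}$, for every odd prime $\ell$.
\end{remark}

\end{document}
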